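\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\im}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Topological concordance to tree-like knots]{Topological concordance to tree-like knots via Casson-Gordon invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topological knot concordance group has infinite rank modulo the subgroup generated by arborescent knots. This remains true if one also divides by all knots with a diagram of tree-width at most $t$ and all knots of simplicial volume at most $V$. The obstruction is an alternating sum of Casson-Gordon invariants.
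\end{abstract}

\maketitle

\section{Introduction}

\subsection{Arborescent knots and concordance}
Let $\CC$ be the group of oriented knots in $S^3$ up to locally flat concordance. We write $g_4(K)$ for the least genus of a locally flat oriented surface in $B^4$ with boundary $K$. It depends only on the class of $K$ in $\CC$, and it vanishes exactly when this class is zero.

A knot is called arborescent if it is the closure of a tangle built from rational tangles by sums and rotations \cite{BS}. Two-bridge knots, pretzel knots and Montesinos knots are examples. Such a knot is assembled from simple parts along a tree, and its double branched cover is the boundary of a plumbing. More generally, one can measure how far a knot is from being tree-like by the least tree-width of its diagrams. Burton, and Makowsky and Mari\~no, asked whether this number is unbounded. De Mesmay, Purcell, Schleimer and Sedgwick \cite{DPSS} proved that it is. Their proof uses essential surfaces and bridge spheres, which are not preserved by concordance.

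We consider the corresponding question for $\CC$: do the knots of bounded tree-width generate it? To our knowledge, it was not known whether every knot is topologically concordant to an arborescent knot. There are related results in the smooth category. The smooth concordance group has infinite rank modulo alternating knots \cite{FLZ}, and the homology cobordism group is not generated by Seifert spaces \cite{HHSZ}. Both proofs use Heegaard Floer homology, so they do not apply to locally flat concordance.

We will show that the knots of bounded tree-width generate a subgroup of infinite corank in $\CC$, and that there are knots arbitrarily far from this subgroup. The examples are algebraically slice.

\subsection{Splittings and their widths}
The following notions allow us to treat several kinds of tree-like knots at once. Throughout, $p$ is an odd prime.

\begin{itemize}
\item $\Sigma(K)$ is the double cover of $S^3$ branched along $K$. If $Z\subset S^3$, then $\wt Z$ is its inverse image in $\Sigma(K)$.

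\item A \emph{splitting} of $K$ is a non-empty finite collection of disjoint closed connected surfaces in $S^3$ which are transverse to $K$. The closures of the complementary components are its \emph{pieces}. Each surface separates $S^3$, so the pieces and the surfaces are the vertices and the edges of a tree.

\item The \emph{branches} at a piece $P$ are the closures of the components of $S^3\setminus P$. There is one for each component of $\partial P$. Their number is $k(P)$.

\item We put $b_p(P)=\dim H_1(\wt P;\Z_p)$.

\item $w_p(K)$ is the least $w$ such that $K$ has a splitting in which every piece satisfies $b_p(P)+k(P)\le w$. The number of pieces is not restricted.

\item The \emph{width} $w(K)$ is the maximum of $w_p(K)$ over all odd primes $p$.

\item $\CW_w$ is the subgroup of $\CC$ generated by the knots of width at most $w$.
\end{itemize}

\subsection{Knots of bounded width}

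\begin{prop}\label{examples}
Let $K$ be a knot.
\begin{enumerate}
\item If $K$ is arborescent, then $w(K)\le 6$.
\item If $K$ has a diagram of tree-width at most $t$, then $w(K)\le 6t+8$.
\item If each hyperbolic piece in the torus decomposition of the exterior of $K$ has volume at most $V$, then $w(K)\le\max(9,cV)$. Here $c$ is a universal constant.
\item One always has $w_p(K)\le \dim H_1(\Sigma(K);\Z_p)+1$.
\end{enumerate}
\end{prop}

Part (3) applies to all iterated torus knots, and to all knots of bounded simplicial volume.

\begin{prop}\label{sums}
If $w_p(G_i)\le w$ for $1\le i\le r$, then $w_p(G_1\#\cdots\# G_r)\le w+2$.
\end{prop}

\subsection{The knots $K(p,n,N)$}\label{construction}
Choose a knot $R$ with a Seifert surface $\Phi$ of genus $n$ whose Seifert matrix is the block sum of $n$ copies of
\[
\begin{bmatrix} 0&(p+1)/2\\ (p-1)/2&0\end{bmatrix}.
\]
Then $R$ is algebraically slice and $H_1(\Sigma(R))=(\Z_p)^{2n}$. Every element of this group is represented by a lift of a loop in $S^3\setminus\Phi$. For each non-zero $h\in H_1(\Sigma(R))$, choose a simple closed curve $\eta_h$ in $S^3\setminus \Phi$ whose two lifts represent $h$ and $-h$. After changing crossings among these curves, we may assume that together they form an unlink in $S^3$. We fix these choices for each $p$ and $n$.

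Let $J_N$ be the connected sum of $N$ right-handed trefoils. Replace a tubular neighborhood of each $\eta_h$ by the exterior of $J_N$, interchanging meridian and longitude. The ambient manifold is again $S^3$, and $R$ becomes a knot $K(p,n,N)$. It has the same Seifert matrix as $R$.

\subsection{Prohibiting concordances}

\begin{thm}\label{main}
Suppose that $g\ge 0$, $1\le w\le p$ and $2n\ge 2g+3w$. If $N$ is sufficiently large, then $K=K(p,n,N)$ satisfies
\[
g_4(mK\,\#\,G)>g
\]
for every $m\ge1$ and every knot $G$ with $w_p(G)\le w$.
\end{thm}

Letting the prime vary, we obtain the following.

\begin{thm}\label{rank}
Let $w\ge1$ and $g\ge0$. There are algebraically slice knots $K_1,K_2,\dots$, each of genus at most $g+\lceil 3w/2\rceil+3$, such that
\[
g_4\Big(x+\sum_i m_i[K_i]\Big)>g
\]
for every $x\in\CW_w$ and every non-zero, finitely supported sequence of integers $m_i$. In particular, $\CC/\CW_w$ has infinite rank.
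\end{thm}

\begin{cor}\label{cor}
Fix $t$ and $V$. Consider the subgroup of $\CC$ generated by all arborescent knots, all knots with a diagram of tree-width at most $t$, and all knots of simplicial volume at most $V$. The quotient of $\CC$ by this subgroup has infinite rank. Moreover, the minimum of $g_4$ on a coset can be arbitrarily large.
\end{cor}

For example, a connected sum of arborescent knots has width at most $8$. So for large $N$, no non-zero multiple of the genus $12$ knot $K(11,12,N)$ is topologically concordant to such a sum.

The genus in Theorem \ref{rank} has the right order of growth in $w$, since a knot of genus $n$ has width at most $2n+1$ by Proposition \ref{examples}(4). For the same reason, the case $g=0$ shows that $\CW_{3w+8}/\CW_w$ already has infinite rank.

\subsection{The obstruction}
Casson and Gordon \cite{CG1,CG2} showed that their invariants of a slice knot vanish on a large subgroup of characters. Gilmer \cite{G2} extended the method to surfaces of positive genus, and Litherland \cite{L} computed the invariants of sums and satellites. Propositions \ref{add}, \ref{test} and \ref{genus} below are versions of these results. We prove them in the form that we need.

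The difficulty in Theorem \ref{main} is that neither the homology of $\Sigma(G)$ nor the invariants of $G$ are bounded. We remove the contribution of $G$ instead of estimating it. Up to a bounded error, this contribution is a sum over the branches at any one piece. Suppose that for each branch we have a character which vanishes on that branch and on the piece. Then $G$ nearly cancels from the alternating sum over all subsets of these characters. The linking form allows us to find a piece for which these characters extend over the relevant 4-manifold and are all non-trivial on one copy of $K$. The contribution of $K$ then survives.

The error estimate is a form of Wall's non-additivity \cite{W1}. As in \cite{G2,CMP}, we control the genus by counting generators. Lemma \ref{twosides} is a linking form version of the no-cloning property of stabilizer codes; compare the cleaning lemma of \cite{BT}. Directing the edges of a tree to locate a vertex is a standard device in the theory of branch-width \cite{RS}.

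\subsection{Conventions}
Manifolds are compact and oriented unless they are infinite covers. A 4-manifold need not be smooth. We write $\beta_i$ for rational Betti numbers. The genus of a disconnected surface is the sum of the genera of its components.

Once $p$ is fixed, $H(K)$ denotes the $p$-primary part of $H_1(\Sigma(K))$, and $\lambda$ denotes its non-singular linking form. If $Z\subset S^3$, then $\im Z\subset H(K)$ is the $p$-primary part of the image of $H_1(\wt Z)$.

\subsection{Organization}
Propositions \ref{examples} and \ref{sums} are proved in \S\ref{sec.width}. In \S\ref{sec.cg} we establish the properties of Casson-Gordon invariants that we use. The alternating sums are estimated in \S\ref{sec.alt}, and the piece at which to take them is found in \S\ref{sec.piece}. The main results are proved in \S\ref{sec.proofs}.

\section{Widths; Proofs of Propositions \ref{examples} and \ref{sums}}\label{sec.width}

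The genus of the boundary of a 3-manifold is at most its first Betti number. Thus every piece $P$ of a splitting satisfies
\begin{equation}\label{half}
\operatorname{genus}(\partial\wt P)\le b_p(P).
\end{equation}

\begin{proof}[Proof of Proposition \ref{examples}]
(1) Split along the boundary spheres of the tangles which occur in the construction of $K$. A piece is either a rational tangle or the region between two tangles and their sum. In the first case $\wt P$ is a solid torus and $k(P)=1$. In the second case $\wt P$ is the product of a pair of pants with a circle \cite{BS}, and $k(P)=3$.

(2) By \cite[\S\S2--3]{DPSS}, $K$ has a splitting by spheres, each meeting $K$ in at most $4t+4$ points, with pieces of two kinds. A piece is either a trivial tangle in a ball, or a three-holed 3-sphere which meets $K$ in arcs lying on an equatorial pair of pants. In both cases $\pi_1(P\setminus K)$ is generated by one meridian for each arc, and there are $a\le 6t+6$ arcs.

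If $a=0$, then $b_p(P)=0$. Otherwise $\pi_1(\wt P)$ is the subgroup of words of even length in a group generated by $a$ involutions, so it has $a-1$ generators. Thus $b_p(P)+k(P)\le 6t+8$.

(3) The Seifert pieces of a knot exterior are torus knot exteriors, cable spaces and composing spaces \cite{JS}. Cut each composing space along further tori into products of a pair of pants with a circle. The group of each Seifert piece now has at most three generators. The group of a hyperbolic piece has at most $c'V$ generators, for a universal constant $c'$ \cite{Ge}.

Use all these tori as the splitting. If there are none, use a small sphere missing $K$. A piece of the exterior whose group has $r$ generators has at most $r$ boundary tori, and the first homology of its double cover has at most $2r$ generators. Gluing back the branch curve does not increase the latter number. So $b_p(P)+k(P)\le 3r$.

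(4) Use one small sphere missing $K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sums}]
Join each $G_i$ to $G_{i+1}$ using small balls which miss the given splittings. Take all the given surfaces together with the connected sum spheres. Each new piece is an old piece with at most two small balls removed. This does not change $b_p$, and it increases $k$ by at most two.
\end{proof}

\section{Casson-Gordon invariants}\label{sec.cg}

\subsection{Definitions}
A \emph{character} of a space $X$ is a homomorphism $\psi:H_1(X)\to\Q/\Z$. We say that $\psi$ \emph{vanishes on} $Y\subset X$ if it kills the image of $H_1(Y)$. In that case $\psi$ is represented by a cocycle which is zero on $Y$. Let $\beta_i(X;\psi)$ be the dimension of the $i$th homology of $X$ with coefficients in $\C$ twisted by $e^{2\pi i\psi}$. For a 4-manifold $V$, let $\Sign(V,\psi)$ be the signature of the twisted intersection form.

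The Casson-Gordon invariant $\sigma(M,\psi)\in\Q$ of a closed 3-manifold is additive under disjoint union and changes sign with the orientation. It satisfies
\begin{equation}\label{defect}
\sigma(\partial V,\psi)=\Sign(V,\psi)-\Sign(V)
\end{equation}
for every 4-manifold $V$ with a character $\psi$. See \cite{CG1,G1}, and see \cite[\S14B]{W2} for topological $V$. We will also use a standard computation \cite[Lemma 3.1]{CG1}. If $M$ is zero surgery on a knot $J$ and $\psi$ takes the meridian to $a$, then $\sigma(M,\psi)$ is the Tristram-Levine signature of $J$ at $e^{2\pi i a}$, up to a universal sign.

For a knot $K$, let $\nu$ be a thin tubular neighborhood and let $E(K)=S^3\setminus\Int\nu$. Let $M(K)$ be the double cover of zero surgery on $K$. Both $M(K)$ and $\Sigma(K)$ are obtained from $\wt E(K)$ by attaching a solid torus. A lift of the longitude bounds in $\wt E(K)$. So each character $\chi$ of $\Sigma(K)$ agrees on $\wt E(K)$ with a unique character of $M(K)$, which we also call $\chi$. Half the linking number with $K$ defines an epimorphism $\phi:H_1(M(K))\to\Z$.

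\begin{deff}
For a character $\chi$ of $\Sigma(K)$ and a non-zero $\xi\in\Q/\Z$, let
\[
\delta_\xi(K,\chi)=\sigma(M(K),\chi+\xi\phi)-\sigma(M(K),\xi\phi).
\]
\end{deff}

We regard a homomorphism $H(K)\to\Q/\Z$ as a character of $\Sigma(K)$ which is zero on the other primary parts.

\begin{lem}\label{branch}
Let $Z\subset S^3$ be a 3-manifold whose boundary is transverse to $K$. A character of $\Sigma(K)$ which vanishes on $\wt Z$ also vanishes on $\wt Z\cup\wt\nu$.
\end{lem}

\begin{proof}
The space $\wt Z\cup\wt\nu$ deformation retracts to $\wt Z\cup\wt K$. Let $z$ be a 1-cycle in the latter space, and let $T$ be the covering involution. Since $T$ fixes $\wt K$, the cycle $z-Tz$ lies in $\wt Z$. Now $T$ acts by $-1$ on $H_1(\Sigma(K))$, so the character kills $2z$. As $H_1(\Sigma(K))$ has odd order, it kills $z$.
\end{proof}

\subsection{Cutting and pasting}

\begin{lem}\label{exchange}
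Let $F$ be a closed surface. Let $X_0,X_1$ be 3-manifolds with boundary $F$, and let $Y_0,Y_1$ be 3-manifolds with boundary $-F$. Let $\psi$ be a character of the union of all four along $F$. Then
\[
\Big|\sum_{a,b\in\{0,1\}}(-1)^{a+b}\sigma(X_a\cup Y_b,\psi)\Big|\le 3\beta_1(F;\psi)+3\beta_1(F).
\]
The term $3\beta_1(F)$ may be omitted if $X_0$ and $X_1$ are copies of the same manifold with boundary $F$, even if the characters on them differ.
\end{lem}

\begin{proof}
Choose four disjoint arcs in the boundary of a disk $D$. Attach $X_0\times I$, $Y_0\times I$, $X_1\times I$ and $Y_1\times I$ to $F\times D$ over these arcs, in this cyclic order. The result $V$ is homotopy equivalent to the union in the statement, so it carries $\psi$. Its boundary consists of the four manifolds $X_a\cup Y_b$, with alternating signs.

The homology of $V$ relative to the four attached parts is that of $F\times(D,\text{four arcs})$. In degree two this has dimension $3\beta_1(F;\psi)$. The homology of each attached part comes from $\partial V$, so it lies in the radical of the intersection form. Hence $|\Sign(V,\psi)|\le3\beta_1(F;\psi)$. In the same way, $|\Sign(V)|\le 3\beta_1(F)$. Now apply (\ref{defect}).

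If $X_0=X_1$, a reflection of $D$ which exchanges their arcs induces an orientation reversing homeomorphism of $V$. So $\Sign(V)=0$.
\end{proof}

Note that $\beta_1(F;\psi)\le\beta_1(F)$. Also $\beta_1(F;\psi)=0$ if $F$ is a torus on which $\psi$ is non-trivial.

\begin{lem}\label{local}
Let $Z_1,\dots,Z_k$ be disjoint 3-manifolds in a closed 3-manifold $M$. Let $\theta_l$ be a character of $M$ which vanishes on $M\setminus\Int Z_l$. Given any character $\psi$ of $M$, put $d(\theta)=\sigma(M,\psi+\theta)-\sigma(M,\psi)$. Then
\[
\Big|d\Big(\sum_l\theta_l\Big)-\sum_l d(\theta_l)\Big|\le 3\sum_l\beta_1(\partial Z_l).
\]
\end{lem}

\begin{proof}
Represent each $\theta_l$ by a cocycle which is zero on $M\setminus \Int Z_l$. Fix $l$ and put $\theta=\theta_1+\dots+\theta_{l-1}$. Apply Lemma \ref{exchange} with $X_a=Z_l$ carrying $\psi+a\theta_l$, and $Y_b=M\setminus\Int Z_l$ carrying $\psi+b\theta$. This gives
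\[
|d(\theta+\theta_l)-d(\theta)-d(\theta_l)|\le3\beta_1(\partial Z_l).
\]
Sum over $l$.
\end{proof}

\subsection{Sums and satellites}
Since $\Sigma(K_1\#K_2)=\Sigma(K_1)\#\Sigma(K_2)$, the group $H(K_1\#K_2)$ is the orthogonal sum of $H(K_1)$ and $H(K_2)$.

\begin{prop}\label{add}
$\delta_\xi(K_1\#K_2,\chi_1\oplus\chi_2)=\delta_\xi(K_1,\chi_1)+\delta_\xi(K_2,\chi_2)$.
\end{prop}

\begin{proof}
Let $B$ be a ball which meets $K_1\#K_2$ in the knotted arc for $K_1$. Then $X=\wt B\setminus\Int\wt\nu$ is a copy of $\wt E(K_1)$. Let $Y_1$ be the closure of its complement in $M(K_1\#K_2)$. By Lemma \ref{branch}, $\chi_1\oplus 0$ vanishes on $Y_1$. Let $Y_0$ be the solid torus with $X\cup Y_0=M(K_1)$.

Give $X_a=X$ the character $a\chi_1+\xi\phi$, give $Y_0$ the character $\xi\phi$, and give $Y_1$ the character $(0\oplus\chi_2)+\xi\phi$. These agree on the torus $\partial X$, where they are non-trivial. Lemma \ref{exchange} gives
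\[
\delta_\xi(K_1\#K_2,\chi_1\oplus\chi_2)-\delta_\xi(K_1\#K_2,0\oplus\chi_2)=\delta_\xi(K_1,\chi_1).
\]
The same argument with the knots interchanged gives $\delta_\xi(K_1\#K_2,0\oplus\chi_2)=\delta_\xi(K_2,\chi_2)$.
\end{proof}

Define $f$ on $\frac1p\Z/\Z$ by $f(a)=2$ if $a$ has a representative in $(1/6,5/6)$, and $f(a)=0$ otherwise. This is the absolute value of the signature of the trefoil at $e^{2\pi ia}$. It is even, $f(0)=0$, and its mean value $\bar f$ is positive.

\begin{prop}\label{test}
There are a sign $\epsilon$ and a constant $C$, independent of $N$, $\chi$ and $\xi$, such that
\[
\Big|\delta_\xi(K(p,n,N),\chi)-2\epsilon N\sum_{h}f(\chi(h))\Big|\le C.
\]
Here $h$ runs over $H(K(p,n,N))=H(R)=(\Z_p)^{2n}$.
\end{prop}

\begin{proof}
First we bound $\sigma(M(R),\chi+\xi\phi)$. The bordism group $\Omega_3(\Z_p\times\Z)$ is finite. So some multiple of $M(R)$ bounds a smooth 4-manifold $V$ over which both $\chi$ and $\phi$ extend. The signatures in (\ref{defect}) are bounded by the number of 2-cells of $V$, independently of $\xi$. There are only finitely many $\chi$.

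The manifold $M(K(p,n,N))$ is obtained from $M(R)$ by replacing a neighborhood of each lift of each $\eta_h$ by $E(J_N)$. This does not change the first homology. Consider one such replacement. In Lemma \ref{exchange}, let $X_0$ be the solid torus, $X_1=E(J_N)$, $Y_0$ the rest of the manifold, and $Y_1=-X_0$. Then $X_0\cup Y_1=S^1\times S^2$, whose invariants are zero, and $X_1\cup Y_1$ is zero surgery on $J_N$.

The character $\chi+\xi\phi$ takes the value $\pm\chi(h)$ on the lift of $\eta_h$. So the replacement changes $\sigma$ by $\epsilon Nf(\chi(h))$, with an error of at most $12$. There are two replacements for each non-zero $h$. Apply this to $\chi$ and to the zero character, and subtract.
\end{proof}

\subsection{Surfaces in the 4-ball}

\begin{prop}\label{genus}
Suppose that $g_4(K)\le g$. There are subgroups $L_0\subset L\subset H(K)$ with the following properties.
\begin{enumerate}
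\item $\lambda(L_0,L)=0$, and $L/L_0$ is generated by $2g$ elements.
\item For all but finitely many $\xi$, every $\chi:H(K)\to\Q/\Z$ which kills $L$ satisfies $|\delta_\xi(K,\chi)|\le16g$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F\subset B^4$ be a connected locally flat surface of genus $g$ with boundary $K$. It has a tubular neighborhood $F\times D^2$ \cite[\S9.3]{FQ}. Its exterior $X$ has $H_1(X)=\Z$ and Euler characteristic $2g$. Choose the product structure so that $H_1(F\times\{1\})$ maps to zero in $H_1(X)$.

Let $Q$ be a handlebody with boundary $F\cup D^2$, and put $X'=X\cup_{F\times S^1}(Q\times S^1)$. Then $H_1(X')=\Z$, and $\partial X'$ is zero surgery on $K$. Let $V$ be the double cover of $X'$, and let $W$ be the double cover of $B^4$ branched along $F$. Thus $\partial V=M(K)$ and $\partial W=\Sigma(K)$. The Euler characteristics of $V$ and $W$ are $4g$ and $2g+1$.

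Let $X'_\infty$ be the infinite cyclic cover of $X'$, with covering transformation $t$. For every prime $\ell$, the Wang sequence shows that $t-1$ is onto on the finitely generated $\Z_\ell[t^{\pm1}]$-module $H_1(X'_\infty;\Z_\ell)$. So this module is finite. For $\ell=2$, the map $t^2-1=(t-1)^2$ is onto as well. Hence $H_1(V;\Q)$ has dimension one and is generated by the lifted meridian. The same holds for the double cover of $X$, so $\beta_1(W)=0$. By duality $\beta_3(V)=\beta_3(W)=0$. Therefore
\[
\beta_2(V)=4g\quad\text{and}\quad\beta_2(W)=2g.
\]

Let $L$ be the $p$-primary part of $\partial H_2(W,\Sigma(K))$, which is the kernel of $H(K)\to H_1(W)$. Define $L_0$ in the same way from the torsion subgroup of $H_2(W,\Sigma(K))$. Then $L/L_0$ has $2g$ generators. A torsion class $z\in H_2(W,\Sigma(K))$ is dual to the Bockstein of a character of $W$. Up to sign, $\lambda(\partial z,\cdot)$ is the restriction of this character, so it kills $L$. This proves (1).

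Suppose that $\chi$ kills $L$. Then $\chi$ extends to a character of $W$ of some order $p^e$. We restrict this to the double cover of $X$, where it kills the lifted meridian. A loop in $F\times\{1\}$ is null-homologous in $X$, and its two lifts are homologous to each other. By the transfer, each lift has order at most two in homology, so $\chi$ kills it too. Thus $\chi$ vanishes on the cover of $F\times S^1$, and it extends over $V$. The homomorphism $\phi$ also extends over $V$.

Let $Y$ be the $(\Z_{p^e}\times\Z)$-cover of $V$ defined by $(\chi,\phi)$. It is a $\Z_{p^e}$-cover of $X'_\infty$. The module $\Z_p[\Z_{p^e}]$ has a finite filtration whose quotients are trivial modules. It follows that $H_1(Y;\Z_p)$ is finite.

Since $V$ has the homotopy type of a finite complex, the chains of $Y$ may be taken to be a finite free complex over $\Z[s^{\pm1}]$, where $s$ generates the factor $\Z$. We have just seen that its first homology over the field $\Z_p(s)$ is zero. Ranks of matrices do not increase under reduction modulo $p$, so its first homology over $\Q(s)$ is zero. Hence the first homology is also zero after setting $s=e^{2\pi i\xi}$, for all but finitely many $\xi$. The resulting complex has the chain complex of $V$ twisted by $\psi=\chi+\xi\phi$ as a direct summand. So $\beta_1(V;\psi)=0$.

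As $\psi$ is non-trivial on $\partial V$, duality gives $\beta_3(V;\psi)=0$. Also $\beta_0(V;\psi)=\beta_4(V;\psi)=0$. Thus $\beta_2(V;\psi)=4g$, and (\ref{defect}) gives $|\sigma(M(K),\psi)|\le8g$. This includes the case $\chi=0$. There are finitely many $\chi$, so (2) follows.
\end{proof}

\section{Alternating sums at a piece}\label{sec.alt}

Let $\chi_1,\dots,\chi_k$ be characters of $\Sigma(K)$. For $I\subset\{1,\dots,k\}$, put $\chi_I=\sum_{j\in I}\chi_j$. Define
\[
\nabla_\xi(K;\chi_1,\dots,\chi_k)=\sum_{I}(-1)^{|I|}\,\delta_\xi(K,\chi_I).
\]
If some $\chi_j$ is zero, the terms cancel in pairs. By Proposition \ref{add}, $\nabla_\xi$ is additive under connected sum.

\begin{prop}\label{alt}
Let $P$ be a piece of a splitting of a knot $G$, with branches $A_1,\dots,A_k$ and $b_p(P)+k\le w$. Suppose that $\chi_j:H(G)\to\Q/\Z$ kills $\im{P\cup A_j}$ for each $j$. Then
\[
|\nabla_\xi(G;\chi_1,\dots,\chi_k)|\le 2^k\cdot 12w .
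\]
\end{prop}

\begin{proof}
Put $Z_l=\wt A_l\cap\wt E(G)$. These are disjoint 3-manifolds which lie in both $\Sigma(G)$ and $M(G)$. Let $\gamma_l$ be the genus of $\partial\wt A_l$.

If $\partial A_l$ meets $G$ in $2a>0$ points, then $\gamma_l\ge a-1$, and $\partial Z_l$ is obtained from $\partial\wt A_l$ by adding $a$ tubes. Otherwise $\partial Z_l$ is $\partial \wt A_l$, possibly together with the torus $\partial\wt\nu$. In each case $\beta_1(\partial Z_l)\le4\gamma_l+2$. By (\ref{half}),
\begin{equation}\label{fourw}
\sum_l\beta_1(\partial Z_l)\le 4b_p(P)+2k\le 4w.
\end{equation}

By Lemma \ref{branch}, $\chi_j$ is represented by a cocycle which is zero on $\wt P\cup\wt A_j\cup\wt\nu$. We may therefore write $\chi_j=\sum_l\chi_j^l$, where $\chi_j^l$ is a cocycle which is zero off $\Int Z_l$, and $\chi_j^j=0$. The same cocycles represent the corresponding characters of $M(G)$. Put $\chi_I^l=\sum_{j\in I}\chi_j^l$. Lemma \ref{local} with $\psi=\xi\phi$, together with (\ref{fourw}), gives
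\[
\Big|\delta_\xi(G,\chi_I)-\sum_l\delta_\xi(G,\chi_I^l)\Big|\le12w
\]
for each of the $2^k$ sets $I$. For fixed $l$, the character $\chi_I^l$ does not depend on whether $l\in I$. So the alternating sum of the numbers $\delta_\xi(G,\chi^l_I)$ is zero.
\end{proof}

\section{The linking form and the choice of a piece}\label{sec.piece}

Let $K=K(p,n,N)$ and $m\ge1$. Suppose that $g_4(mK\#G)\le g$. We have an orthogonal decomposition
\[
H(mK\#G)=H^{(1)}\oplus\dots\oplus H^{(m)}\oplus H(G),
\]
where each $H^{(i)}$ is a copy of $H(K)=(\Z_p)^{2n}$. Let $L_0\subset L$ be the subgroups of $H(mK\#G)$ given by Proposition \ref{genus}.

Fix a splitting of $G$. In this section $\wt Z$ and $\im Z$ refer to the knot $G$, so that $\im Z\subset H(G)$. Define the $\Z_p$-vector space
\[
U(Z)=H^{(1)}\cap\big(L+\im Z\big).
\]
We will use twice the fact that a subgroup of an abelian group with $r$ generators can be generated by $r$ elements.

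\begin{lem}\label{twosides}
Let $S$ be a surface of the splitting, with sides $A$ and $B$. Let $\gamma$ be the genus of $\wt S$. Then
\[
\dim U(A)+\dim U(B)\le 2n+2g+\gamma.
\]
\end{lem}

\begin{proof}
Since $\Sigma(G)$ is a rational homology sphere, the Mayer-Vietoris sequence gives $\beta_1(\wt A)+\beta_1(\wt B)=2\gamma$. By symmetry we may assume that $\beta_1(\wt A)\le\gamma$.

Let $\im A_0\subset\im A$ be the subgroup which comes from the torsion of $H_1(\wt A)$. Then $\im A/\im A_0$ has $\gamma$ generators. A torsion cycle in $\wt A$ has a multiple which bounds in $\wt A$, so $\lambda(\im A_0,\im B)=0$.

Put $U_0=H^{(1)}\cap(L_0+\im A_0)$. The quotient $U(A)/U_0$ embeds in $(L+\im A)/(L_0+\im A_0)$. Therefore
\[
\dim U(A)\le\dim U_0+2g+\gamma.
\]
Take $y\in U_0$ and $y'\in U(B)$. There are $a\in\im A_0$ and $b\in\im B$ with $y-a\in L_0$ and $y'-b\in L$. As $H^{(1)}$ is orthogonal to $H(G)$,
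\[
0=\lambda(y-a,y'-b)=\lambda(y,y')+\lambda(a,b)=\lambda(y,y').
\]
The form is non-singular on $H^{(1)}$, so $\dim U_0+\dim U(B)\le2n$.
\end{proof}

\begin{prop}\label{piece}
Suppose that $2n\ge2g+3w$, and that every piece of the splitting satisfies $b_p(P)+k(P)\le w$. Then there is a piece $P$ such that $U(P\cup A)\ne H^{(1)}$ for every branch $A$ at $P$.
\end{prop}

\begin{proof}
By Lemma \ref{twosides}, each surface has a side $A$ with $\dim U(A)\le n+g+\gamma/2$. Choose such a side, and direct the corresponding edge of the tree away from it. A finite directed tree has a vertex with no outgoing edge. Let $P$ be this piece, and put $b=b_p(P)$. Then $b\le w-1$. By (\ref{half}), each branch $A$ at $P$ satisfies
\[
\dim U(A)\le n+g+b/2.
\]

The surface $\wt P\cap\wt A$ has at most two components. So $H_1(\wt P\cup\wt A)$ is generated by $H_1(\wt P)$, $H_1(\wt A)$ and at most one more element. The group $\im P$ is a finite $p$-group which is a quotient of $H_1(\wt P)$, so it has $b$ generators. Thus $\im{P\cup A}/\im A$ has $b+1$ generators. It follows that
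\[
\dim U(P\cup A)\le n+g+\frac{3b}2+1\le n+g+\frac{3w-1}2<2n. \qedhere
\]
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{rank}, and Corollary \ref{cor}}\label{sec.proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be the constant of Proposition \ref{test}. Take $N$ so large that
\begin{equation}\label{large}
2N\bar f>2^w(C+16g+12w).
\end{equation}
Suppose that $g_4(mK\#G)\le g$, where $m\ge 1$ and $w_p(G)\le w$. We keep the notation of \S\ref{sec.piece}, using a splitting which realizes $w_p(G)$. Fix a non-zero $\xi$ for which Proposition \ref{genus}(2) holds for $mK\#G$. Let $P$ be the piece given by Proposition \ref{piece}, with branches $A_1,\dots,A_k$. We have $1\le k\le w\le p$.

Let $\CM_j$ be the group of homomorphisms $H(mK\#G)\to\Q/\Z$ which kill $L+\im{P\cup A_j}$. Choose $\chi_j\in\CM_j$ for each $j$. Write $\chi_j^{(i)}$ for the restriction of $\chi_j$ to $H^{(i)}$, and put
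\[
D_i=\nabla_\xi\big(K;\chi_1^{(i)},\dots,\chi_k^{(i)}\big).
\]
Every $\chi_I$ kills $L$, so $|\nabla_\xi(mK\#G;\chi_1,\dots,\chi_k)|\le 2^k\cdot16g$. By additivity and Proposition \ref{alt},
\begin{equation}\label{upper}
|D_1+\dots+D_m|\le2^w(16g+12w).
\end{equation}

Now let $\bar D_i$ be the average of $D_i$ over $\CM_1\times\dots\times\CM_k$. Call $i$ \emph{active} if no $\CM_j$ vanishes identically on $H^{(i)}$. If $i$ is not active, then $D_i=0$ for all choices. By Proposition \ref{piece}, $H^{(1)}$ is not contained in any $L+\im{P\cup A_j}$. So $i=1$ is active.

Let $i$ be active. For $h\in H^{(i)}$, consider
\[
e(h)=\sum_I(-1)^{|I|}f(\chi_I(h)).
\]
If all the elements of some $\CM_j$ kill $h$, then $e(h)=0$. Otherwise the values $\chi_j(h)$ are independent and uniformly distributed in $\frac1p\Z/\Z$. Then $\chi_I(h)$ is uniformly distributed for each non-empty $I$, and $f(\chi_\emptyset(h))=0$. So the average of $e(h)$ is
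\[
\bar f\sum_{I\ne\emptyset}(-1)^{|I|}=-\bar f.
\]
The second case occurs for at least one $h$. Indeed, the elements killed by $\CM_j$ form a proper subspace of $H^{(i)}$, and a vector space over $\Z_p$ is not the union of $k\le p$ proper subspaces.

Proposition \ref{test} and (\ref{large}) now give
\[
-\epsilon\bar D_i\ge2N\bar f-2^kC>2^w(16g+12w)
\]
for every active $i$. The other $\bar D_i$ are zero, and at least one $i$ is active. This contradicts the average of (\ref{upper}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Let $n=g+\lceil3w/2\rceil+3$, so that $2n\ge2g+3(w+2)$. Let $p_1<p_2<\cdots$ be the primes which are at least $w+2$. Put $K_i=K(p_i,n,N_i)$, where $N_i$ is large enough for Theorem \ref{main} to hold with $w+2$ in place of $w$. These knots are algebraically slice and have genus at most $n$.

Consider $x+\sum m_j[K_j]$, where $x\in\CW_w$ and some $m_i$ is non-zero. Mirror images and reversal preserve $g_4$ and all the numbers $w_p$. So we may assume that $m_i>0$. The class is represented by $m_iK_i\#G$, where $G$ is a connected sum of knots of width at most $w$ and of knots $\pm K_j$ with $j\ne i$.

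For $j\ne i$ we have $H_1(\Sigma(K_j);\Z_{p_i})=0$. So $w_{p_i}(\pm K_j)\le1$ by Proposition \ref{examples}(4). Proposition \ref{sums} gives $w_{p_i}(G)\le w+2$, and Theorem \ref{main} gives $g_4(m_iK_i\#G)>g$. In particular the class is not zero. Thus the $K_i$ are linearly independent in $\CC/\CW_w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The simplicial volume of a knot is a fixed multiple of the total volume of the hyperbolic pieces of its exterior. So by Proposition \ref{examples}, the subgroup lies in $\CW_w$ for some $w$. Apply Theorem \ref{rank}.
\end{proof}

\end{document}
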